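\documentclass[12pt,leqno,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\D}{{\mathbb D}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\wt}{\widetilde}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}

\title[Bounded symbols on model spaces]{Bounded symbols of truncated Toeplitz operators and one-component inner functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the conjecture of Baranov, Bessonov and Kapustin that every bounded truncated Toeplitz operator on the model space $K^2_\theta$ has a bounded symbol if and only if the inner function $\theta$ is one-component. The proof tests the associated Hankel forms on a factorized reproducing kernel. We solve the same problem for operators from $K^p_{\theta_1}$ to $K^p_{\theta_2}$, $1<p<\infty$, characterize the corresponding weak factorization, and give sharp bounds for the norm of the symbol in terms of the level sets of $\theta$.
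\end{abstract}
\maketitle

\section{Introduction}

Let $\D$ be the unit disc and let $m$ be the normalized Lebesgue measure on $\T=\partial\D$. For a nonconstant inner function $\theta$ and $1\le p\le\infty$, the model space $K^p_\theta$ is
\[
K^p_\theta:=H^p\cap\theta\,\ov{zH^p}.
\]
If $1<p<\infty$ and $P_+$ is the Riesz projection, then $P_\theta f:=P_+f-\theta P_+(\ov\theta f)$ is a bounded projection from $L^p=L^p(\T,m)$ onto $K^p_\theta$. It maps trigonometric polynomials to bounded functions, so $K^\infty_\theta$ is dense in $K^p_\theta$.

Let $\theta_1,\theta_2$ be nonconstant inner functions and let $\varphi\in L^s$ for some $s>1$. The \emph{truncated Toeplitz operator} with symbol $\varphi$ is
\[
A_\varphi f:=P_{\theta_2}(\varphi f)\qquad(f\in K^\infty_{\theta_1}).
\]
Different symbols may give the same operator. If one of them is in $L^\infty$, the operator extends boundedly from $K^p_{\theta_1}$ to $K^p_{\theta_2}$. Our purpose is to determine when the converse holds, that is, when Nehari's theorem is valid for model spaces.

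For $\theta_1=\theta_2=\theta$ and $p=s=2$ the question was raised by Sarason \cite{Sar}. Rochberg \cite{Roc} had proved the converse for the Paley--Wiener space (see \cite{Kul} for $p\ne2$). Baranov, Chalendar, Fricain, Mashreghi and Timotin \cite{BCFMT} showed, by means of rank one operators, that it fails for some $\theta$. Operators between two different model spaces are studied in \cite{CP}.

Following Cohn \cite{Cohn}, consider the level sets
\[
\Omega_r(\theta):=\{z\in\D:\,|\theta(z)|<r\}\qquad(0<r<1).
\]
The function $\theta$ is called \emph{one-component} if one of them is connected. Baranov, Bessonov and Kapustin \cite{BBK} proved that all bounded truncated Toeplitz operators on $K^2_\theta$ have bounded symbols exactly when $K^1_{\theta^2}$ and $K^2_{\theta^2}$ have the same Carleson measures, and that this is also equivalent to a weak factorization property. They deduced that these conditions hold if $\theta$ is one-component, and fail if some Clark measure of $\theta$ is not discrete. They conjectured that the conditions hold \emph{only} for one-component functions; see also the survey \cite{CFT}. Later, Bessonov \cite{Bes} described the bounded operators in the one-component case by a discrete BMO condition, and O'Loughlin \cite{OL} reformulated the problem in terms of compact operators. To our knowledge the conjecture has remained open.

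The closest result in the direction of the conjecture is due to Aleksandrov \cite{Ale}: $\theta$ is one-component if and only if the Carleson measures of the model spaces of $\theta$ are the same for all exponents $p\in(0,\infty)$. One cannot pass from the exponents $1$ and $2$ to the others by interpolation, since \cite{Ale} also contains a measure which is Carleson for $K^1_\theta$ and $K^2_\theta$ but for no $K^p_\theta$ with $1<p<2$.

The case $\theta_1=\theta_2$, $p=2$ of our first theorem proves the conjecture.

\begin{thm}\label{thm:main1}
Let $\theta_1,\theta_2$ be nonconstant inner functions and $1<p<\infty$. Every bounded truncated Toeplitz operator from $K^p_{\theta_1}$ to $K^p_{\theta_2}$ has a bounded symbol if and only if
\begin{equation}\label{eqn:cond}
\theta_1,\ \theta_2\ \text{are one-component}\quad\text{and}\quad 1-|\theta_1|\simeq1-|\theta_2|\ \text{ on }\D.
\end{equation}
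If \eqref{eqn:cond} fails and $s_1\ge s_2\ge\dots>0$, then there is $\varphi\in L^{\min(p,p')}$ such that $A_\varphi$ is bounded, its $n$-th approximation number is at most $s_n$ for all $n$, and it has no bounded symbol.
\end{thm}

The second theorem concerns factorization and embeddings. The weak product $K^p_{\theta_1}\odot K^{p'}_{\theta_2}$ is the Banach space of the sums $\sum_jf_jg_j$, $f_j\in K^p_{\theta_1}$, $g_j\in K^{p'}_{\theta_2}$, with $\sum_j\|f_j\|_p\|g_j\|_{p'}<\infty$, normed by the infimum of the latter sums. We put
\[
Y_\theta:=H^1\cap\theta\,\ov{z^2H^1},
\]
and we write $\mathcal C_p(\theta)$ for the set of finite positive measures $\mu$ on $\D$ such that $K^p_\theta$ embeds boundedly in $L^p(\mu)$.

\begin{thm}\label{thm:main2}
Let $\theta,\theta_1,\theta_2$ be nonconstant inner functions and $1<p<\infty$.
\begin{enumerate}
\item $K^p_{\theta_1}\odot K^{p'}_{\theta_2}=Y_{\theta_1\theta_2}$ if and only if \eqref{eqn:cond} holds. In that case two products suffice to represent each function, with control of the norms.
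\item $\mathcal C_p(\theta)\subset\mathcal C_1(\theta)$ if and only if $\theta$ is one-component.
\end{enumerate}
\end{thm}

For $\theta_1=\theta_2$ and $p=2$, the sufficiency in (1) is proved in \cite{BBK}, with four products. The sufficiency in (2) is known \cite{VT,Ale}.

One step of our approach resembles the work of Cascante, F\`abrega, Pascuas and Pel\'aez \cite{CFPP} on small Hankel operators on generalized Fock spaces. They obtain pointwise information from a Hankel form by writing a reproducing kernel as $G_0G_1$, where $G_0$ is an explicit function without zeros and $G_1$ is the quotient, and estimating the two factors separately. We do this with a reproducing kernel $F_\lambda$ for $Y_\theta\cap H^2$. The zero-free factor $G_0$ is the kernel of $K^2_\theta$, and the quotient $G_1$ turns out to be the kernel of another model space, that of the Schur transform of $\theta$ at $\lambda$. Their norms are
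\[
\|G_0\|_2^2=\frac{1-|\theta(\lambda)|^2}{1-|\lambda|^2},\qquad
\|G_1\|_2^2=\frac{1-|c_\theta(\lambda)|^2}{1-|\lambda|^2},
\]
where
\[
c_\theta(\lambda):=\frac{(1-|\lambda|^2)\,\theta'(\lambda)}{1-|\theta(\lambda)|^2}
\]
is the hyperbolic derivative. Nehari's theorem on $K^2_\theta$ forces $\|G_1\|_2\lesssim\|G_0\|_2$. Hence $|c_\theta|$ is close to $1$ wherever $|\theta|$ is, and this allows us to retract $\D$ onto a level set of $\theta$.

The argument is quantitative. Let $N(\theta)\in[1,\infty]$ be the best constant $N$ such that each bounded truncated Toeplitz operator $A$ on $K^2_\theta$ has a symbol $\psi$ with $\|\psi\|_\infty\le N\|A\|$. Let
\[
\delta(\theta):=\sup\{1-r:\ \Omega_r(\theta)\text{ is connected}\},
\]
with $\delta(\theta)=0$ if $\theta$ is not one-component.

\begin{thm}\label{thm:main3}
There is an absolute constant $C$ such that, for every one-component inner function $\theta$,
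\[
\frac1{C\,\delta(\theta)\log(e/\delta(\theta))}\le N(\theta)\le\frac C{\delta(\theta)}.
\]
Each of the two bounds is attained, up to an absolute constant, by a family of finite Blaschke products with $\delta(\theta)\to0$.
\end{thm}

Section \ref{sect:prelim} collects what we need about Hankel forms, kernels and level sets. Theorems \ref{thm:main1}, \ref{thm:main2} and \ref{thm:main3} are proved in Sections \ref{sect:1}, \ref{sect:2} and \ref{sect:3}, in that order.

\subsection{Notations}
We write $A\lesssim B$ if $A\le CB$ with $C$ independent of the functions and points being estimated, and $A\simeq B$ if also $B\lesssim A$. We put $\langle f,g\rangle:=\int_\T f\ov g\,dm$. The exponent $p\in(1,\infty)$ is fixed, $p'$ is its conjugate, and
\[
q:=\max(p,p'),\qquad \Theta:=\theta_1\theta_2,\qquad W_p:=K^p_{\theta_1}\odot K^{p'}_{\theta_2},\qquad u_\theta:=1-|\theta|^2.
\]
The letters $\theta,\vartheta,\theta_1,\theta_2$ always denote nonconstant inner functions.

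\section{Preliminaries}\label{sect:prelim}

\subsection{Model spaces and Hankel forms}

Each space $K^s_\theta$ carries the isometric conjugation $\wt f:=\theta\ov z\ov f$, which satisfies $\langle\wt f,\wt g\rangle=\langle g,f\rangle$. The inner function used in $\wt f$ is always that of the space in which $f$ is taken. For $f\in K^s_\theta$ we have $zf\in K^s_\theta$ if and only if $\wt f(0)=0$. In particular, $Y_\theta=\{F\in K^1_\theta:\wt F(0)=0\}$.

For $F\in Y_\Theta$ we put $F^\sharp:=\Theta\ov z^2\ov F\in H^1$. If $f\in K^p_{\theta_1}$ and $g\in K^{p'}_{\theta_2}$, then $\Theta\ov z^2\ov{fg}=\wt f\,\wt g$. So $W_p$ is contractively contained in $Y_\Theta$, which is a closed subspace of $H^1$.

The operator $A_\varphi$ corresponds to a Hankel form. Namely, if
\[
L_\varphi(F):=\int_\T\varphi\,\ov{\theta_2}\,z\,F\,dm,
\]
then
\begin{equation}\label{eqn:form}
\langle A_\varphi f,\wt g\rangle=L_\varphi(fg)\qquad(f\in K^\infty_{\theta_1},\ g\in K^\infty_{\theta_2}).
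\end{equation}
Thus $A_\varphi=A_\psi$ if and only if $L_\varphi$ and $L_\psi$ agree on these products. Since $P_{\theta_2}$ is bounded on $L^{p'}$, the operator $A_\varphi$ is bounded from $K^p_{\theta_1}$ to $K^p_{\theta_2}$ if and only if $|L_\varphi(fg)|\le B\|f\|_p\|g\|_{p'}$ for some $B$. The best $B$ satisfies $B\le\|A_\varphi\|\le C_pB$, with $C_2=1$.

\begin{lem}\label{lem:five}
Every $F\in Y_\Theta\cap H^q$ can be written as $\sum_{j=1}^5f_jg_j$, with $f_j\in K^q_{\theta_1}$, $g_j\in K^q_{\theta_2}$ and $\sum_j\|f_j\|_q\|g_j\|_q\le C(\theta_1,\theta_2,q)\|F\|_q$.
\end{lem}

\begin{proof}
Let $a_i=\theta_i(0)$, $x_i=1-\ov{a_i}\theta_i$ and $y_i=\wt{x_i}=(\theta_i-a_i)/z$. Then $x_i,y_i\in K^\infty_{\theta_i}$, the function $x_i$ reproduces the value at $0$, and
\[
x_i+\ov{a_i}zy_i=1-|a_i|^2,\qquad zy_i+a_ix_i=(1-|a_i|^2)\theta_i.
\]
As $\operatorname{Re}x_2>0$, we have $\langle y_1x_2,y_1\rangle\ne0$. After subtracting a multiple of the product $y_1x_2$, we may assume that $\langle F,y_1\rangle=0$.

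Write $F=f+\theta_1g$, where $f=P_{\theta_1}F$ and $g\in K^q_{\theta_2}$. Then $\wt f(0)=\langle\wt f,x_1\rangle=\langle y_1,F\rangle=0$. Since $\wt F=\theta_2\wt f+\wt g$ vanishes at $0$, also $\wt g(0)=0$. Hence $zf\in K^q_{\theta_1}$, $zg\in K^q_{\theta_2}$, and
\[
F=\frac{f\,x_2+\ov{a_2}\,(zf)\,y_2}{1-|a_2|^2}+\frac{y_1\,(zg)+a_1\,x_1\,g}{1-|a_1|^2}.\qedhere
\]
\end{proof}

\begin{cor}\label{cor:functional}
Let $\ell\in W_p^*$. There is $\varphi\in L^{q'}$ such that $\ell=L_\varphi$ on $Y_\Theta\cap H^q$, and $\|A_\varphi\|\le C_p\|\ell\|$. If $\psi\in L^\infty$ is a symbol of $A_\varphi$, then
\[
|\ell(F)|\le\|\psi\|_\infty\|F\|_1\qquad(F\in Y_\Theta\cap H^q).
\]
\end{cor}

\begin{proof}
By Lemma \ref{lem:five}, $\ell$ is continuous on $Y_\Theta\cap H^q$ for the $L^q$ norm. So the Hahn--Banach theorem provides $\varphi$, and \eqref{eqn:form} gives the bound for $\|A_\varphi\|$. The functionals $\ell$ and $L_\psi$ agree on $K^\infty_{\theta_1}\cdot K^\infty_{\theta_2}$. By density they agree on $K^q_{\theta_1}\cdot K^q_{\theta_2}$, and by Lemma \ref{lem:five} on $Y_\Theta\cap H^q$.
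\end{proof}

\subsection{The reproducing kernel}

The reproducing kernel of $K^2_\theta$ at $\lambda\in\D$ and its conjugate are
\[
k^\theta_\lambda(z)=\frac{1-\ov{\theta(\lambda)}\theta(z)}{1-\ov\lambda z},\qquad
\wt k^\theta_\lambda(z)=\frac{\theta(z)-\theta(\lambda)}{z-\lambda},
\]
and $\|k^\theta_\lambda\|_2^2=u_\theta(\lambda)/(1-|\lambda|^2)$.

\begin{lem}\label{lem:kernel}
For $s\in\{p,p'\}$ we have
$\|k^\theta_\lambda\|_s\lesssim u_\theta(\lambda)^{1/q}(1-|\lambda|^2)^{-1/s'}$.
\end{lem}

\begin{proof}
Let $k=k^\theta_\lambda$ and $b=\|k\|_2^2$, and note that $|k|\le2/|1-\ov\lambda z|$. If $s\ge2$, use $\|k\|_s\le b^{1/s}\|k\|_\infty^{1-2/s}$ and $\|k\|_\infty\le4/(1-|\lambda|^2)$. If $s<2$, use $m\{|k|>t\}\lesssim\min(t^{-1},bt^{-2})$ to get
\[
\|k\|_s^s\lesssim\int_0^bt^{s-2}\,dt+b\int_b^\infty t^{s-3}\,dt\simeq b^{s-1}.\qedhere
\]
\end{proof}

Consequently, the evaluation at $\lambda$ has norm on $W_p$ at most
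\begin{equation}\label{eqn:kappa}
\kappa(\lambda):=\|k^{\theta_1}_\lambda\|_{p'}\|k^{\theta_2}_\lambda\|_p
\lesssim\frac{\bigl(u_{\theta_1}(\lambda)u_{\theta_2}(\lambda)\bigr)^{1/q}}{1-|\lambda|^2}.
\end{equation}
The operator that Corollary \ref{cor:functional} attaches to this functional is
\[
T_\lambda f:=f(\lambda)\,\wt k^{\theta_2}_\lambda,
\]
and $\|T_\lambda\|\le\kappa(\lambda)$. For $\theta_1=\theta_2$ these rank one operators were found in \cite{Sar}.

\subsection{Level sets of inner functions}

The facts in this subsection are of a classical nature. We prove them in the form in which they will be used.

\begin{lem}\label{lem:level}
Let $0<r<1$.
\begin{enumerate}
\item On each component of $\Omega_r(\theta)$ we have $\inf|\theta|=0$. Hence, if $\Omega_r(\theta)$ is connected, so is $\Omega_{r'}(\theta)$ for $r<r'<1$.
\item If $\sup_{\Omega_r(\theta)}|\vartheta|<1$, then $u_\theta\lesssim u_\vartheta$ on $\D$.
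\item If $u_\theta\simeq u_\vartheta$ on $\D$ and $\theta$ is one-component, then so is $\vartheta$.
\item If $\Omega_r(\theta)$ is connected and contains $0$ and $w$, then $|\theta|^2<r$ on the segment $[0,w]$.
\end{enumerate}
\end{lem}

\begin{proof}
We use twice that a bounded nonnegative subharmonic function on $\D$ with radial limits $0$ almost everywhere vanishes identically.

(1) If $\inf_U|\theta|>0$ on a component $U$, the function equal to $\log(r/|\theta|)$ on $U$ and to $0$ elsewhere contradicts this principle. Thus every component of $\Omega_{r'}(\theta)$ meets $\Omega_r(\theta)$.

(2) Choose $0<\gamma\le1$ with $\sup_{\Omega_r(\theta)}|\vartheta|<r^\gamma$. The bounded function $\log^+\bigl(|\vartheta|/\max(|\theta|,r)^\gamma\bigr)$ vanishes near $\ov{\Omega_r(\theta)}\cap\D$ and is subharmonic off that set. So it vanishes identically, and
\[
1-|\vartheta|\ge1-\max(|\theta|,r)^\gamma\ge\gamma(1-r)(1-|\theta|).
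\]

(3) There are $r,r'<1$ such that $\Omega_r(\theta)$ is connected and $\Omega_{1/2}(\vartheta)\subset\Omega_r(\theta)\subset\Omega_{r'}(\vartheta)$. By (1), every component of $\Omega_{r'}(\vartheta)$ meets, and hence contains, $\Omega_r(\theta)$.

(4) We use Lindel\"of's reflection argument. Assume that $w>0$, and join $0$ to $w$ by a path $\gamma$ in $\Omega_r(\theta)$. Let $\Gamma$ be the closed curve formed by $\gamma$ and the reversed mirror image of $\gamma$ in the real axis. The function $g(z)=\theta(z)\ov{\theta(\ov z)}$ satisfies $|g|<r$ on $\Gamma$. If $x\in[0,w]$ is not on $\Gamma$, the increment of $\arg(z-x)$ along $\gamma$ is an odd multiple of $\pi$, so $\Gamma$ has odd index about $x$. By the maximum principle, $|\theta(x)|^2=|g(x)|<r$ for all $x\in[0,w]$.
\end{proof}

Since
\begin{equation}\label{eqn:u}
\max(u_{\theta_1},u_{\theta_2})\le u_\Theta\le u_{\theta_1}+u_{\theta_2},
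\end{equation}
part (3) shows that \eqref{eqn:cond} is equivalent to
\begin{equation}\label{eqn:cond2}
\Theta\ \text{is one-component}\quad\text{and}\quad u_\Theta\lesssim u_{\theta_i}\ \text{ on }\D\quad(i=1,2).
\end{equation}

The next lemma is related to the known description of one-component functions as covering maps over an annulus; see \cite{IU}.

\begin{lem}\label{lem:retract}
If $|c_\theta|\ge1/2$ on $U=\{z\in\D:|\theta(z)|>r\}$, then $\Omega_{r'}(\theta)$ is connected for every $r'\in(r,1)$.
\end{lem}

\begin{proof}
Fix $s\in(r,1)$. The vector field $-\theta/\theta'$ is holomorphic on $U$. Given $z_0$ with $|\theta(z_0)|\ge s$, let $z(t)$ be its integral curve with $z(0)=z_0$. Then $\theta(z(t))=e^{-t}\theta(z_0)$. As long as $0\le t\le t(z_0):=\log(|\theta(z_0)|/s)$, we have $|\theta(z(t))|\ge s$ and
\[
\frac{|z'(t)|}{1-|z(t)|^2}=\frac{|\theta(z(t))|}{|c_\theta(z(t))|\,u_\theta(z(t))}\le\frac2{u_\theta(z_0)}.
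\]
So the curve stays in a compact subset of $U$, and it exists up to time $t(z_0)$.

Map $z_0$ to $z(t(z_0))$ if $|\theta(z_0)|\ge s$, and to itself if $|\theta(z_0)|\le s$. This is a continuous map from $\D$ onto $\{z\in\D:|\theta(z)|\le s\}$, so that set is connected. Finally, $\Omega_{r'}(\theta)$ is the increasing union of these sets for $r<s<r'$.
\end{proof}

\section{Proof of Theorem \ref{thm:main1}}\label{sect:1}

\subsection{Proof of the sufficiency}

The link between factorization and majorants of the form $\sum|e_j|^2$, $e_j\in K^2_\theta$, comes from \cite{BBK}. We construct such majorants explicitly, and then use a matrix spectral factorization in place of a scalar one.

\begin{prop}\label{prop:factor}
Assume that $\Omega_r(\Theta)$ is connected for some $r\in[1/2,1)$, and that $u_{\theta_i}\ge\eta\,u_\Theta$ on $\D$ for $i=1,2$ and some $\eta>0$. Then every $F\in Y_\Theta$ can be written as $F=f_1g_1+f_2g_2$, with $f_k\in K^p_{\theta_1}$, $g_k\in K^{p'}_{\theta_2}$ and
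\[
\|f_1\|_p\|g_1\|_{p'}+\|f_2\|_p\|g_2\|_{p'}\le B\,\|F\|_1,
\]
where $B$ does not depend on $F$. For $p=2$ one can take $B=C/(\eta(1-r))$, with $C$ absolute. If $F$ is bounded, the four factors belong to $L^s$ for all $s<\infty$.
\end{prop}

\begin{proof}
Let $\tau$ be an automorphism of $\D$. The map $f\mapsto(f\circ\tau)\sqrt{\tau'}$ is an isomorphism from $K^s_\theta$ onto $K^s_{\theta\circ\tau}$, isometric for $s=2$, and $F\mapsto(F\circ\tau)\tau'$ is an isometry from $Y_\Theta$ onto $Y_{\Theta\circ\tau}$. Both facts follow from the identity $z\tau'/\tau=|\tau'|$ on $\T$. So we may assume that $0\in\Omega:=\Omega_r(\Theta)$. We also assume that $F\ne0$, and we put $\beta=\eta(1-r)$, $p_1=p$ and $p_2=p'$.

\emph{Step 1: a covering.} By Lemma \ref{lem:level}(4) and continuity,
\begin{equation}\label{eqn:star}
|\Theta|^2\le r\quad\text{on }[0,w]\cap\D,\quad\text{for every }w\in\ov\Omega.
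\end{equation}
Since $\Theta$ is inner, it follows that $m(\T\cap\ov\Omega)=0$.

Let $d(\zeta)=\dist(\zeta,\Omega)<1$ for $\zeta\in\T$, and let $I(\zeta,t)=\{\xi\in\T:|\xi-\zeta|<t\}$. Choose a maximal family of points $\zeta_j\in\T\setminus\ov\Omega$ such that the arcs $I(\zeta_j,d_j/40)$, $d_j=d(\zeta_j)$, are disjoint. As $d$ is $1$-Lipschitz, the arcs $I_j=I(\zeta_j,d_j/8)$ cover $\T\setminus\ov\Omega$, and the overlap of the arcs $I_j^*=I(\zeta_j,d_j/2)$ is bounded by an absolute constant.

We have $|\Theta|\ge1/2$ on the part of the disc $\{|z-\zeta_j|<d_j\}$ that lies in $\D$. So $\Theta$ extends analytically to that disc by reflection, with $|\Theta|\le2$. By Morera's theorem $F$ extends there too, by the formula
\[
F(z)=z^{-2}\,\Theta(z)\,\ov{F^\sharp(1/\ov z)}\qquad(|z|>1).
\]
Let $F^*(\xi)=\sup_{0<t<1}(|F(t\xi)|+|F^\sharp(t\xi)|)$. If $|z-\zeta_j|<d_j/4$ and $|z|\neq1$, then $z/|z|\in I_j^*$ and $|F(z)|\le2F^*(z/|z|)$. Put $v_j=\sup_{I_j}|F|$. The mean value inequality on discs of radius $d_j/8$ and the radial maximal theorem for $H^1$ give, with absolute constants,
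\begin{equation}\label{eqn:sum}
\sum_jv_jd_j\lesssim\sum_j\int_{I_j^*}F^*\,dm\lesssim\|F\|_1.
\end{equation}

\emph{Step 2: two majorants.} Take $w_j\in\ov\Omega$ with $|w_j-\zeta_j|=d_j$, and let $\lambda_j=(1-d_j)w_j/|w_j|\in[0,w_j]$. Then $1-|\lambda_j|=d_j$ and $|\lambda_j-\zeta_j|\le2d_j$. Moreover $u_{\theta_i}(\lambda_j)\ge\beta$, by \eqref{eqn:star}. Therefore the functions
\[
e_{ij}:=\frac{k^{\theta_i}_{\lambda_j}}{k^{\theta_i}_{\lambda_j}(\lambda_j)}
=\frac{1-\ov{\theta_i(\lambda_j)}\theta_i}{u_{\theta_i}(\lambda_j)}\cdot\frac{1-|\lambda_j|^2}{1-\ov{\lambda_j}z}
\]
satisfy
\[
|e_{ij}|\ge\tfrac16\ \text{ on }I_j,\qquad
\|e_{ij}\|_2^2\le\frac{2d_j}\beta,\qquad
|e_{ij}|\lesssim\frac{\mathcal M\chi_{I_j}}\beta\ \text{ on }\T,
\]
where $\mathcal M$ is the Hardy--Littlewood maximal operator. Define
\[
M_i:=72\sum_jv_j^{2/p_i}|e_{ij}|^2\qquad(i=1,2).
\]
Then $\sqrt{M_1M_2}\ge2|F|$ almost everywhere on $\T$. The vector-valued maximal inequality of Fefferman and Stein \cite{FS} gives
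\[
\|M_i^{1/2}\|_s\le\frac{C_s}\beta\,\Bigl\|\Bigl(\sum_jv_j^{2/p_i}\chi_{I_j}\Bigr)^{1/2}\Bigr\|_s\qquad(1<s<\infty).
\]
For $s=p_i$, \eqref{eqn:sum} and the bounded overlap yield $\|M_i^{1/2}\|_{p_i}\lesssim\beta^{-1}\|F\|_1^{1/p_i}$. If $F$ is bounded, we get $M_i\in L^s$ for all $s<\infty$. If $p=2$, termwise integration gives the better bound $\|M_i\|_1\le C\beta^{-1}\|F\|_1$.

It is thus enough to find a factorization with $|f_k|^2\le M_1$ and $|g_k|^2\le M_2$.

\emph{Step 3: the factorization.} The series $\ov z\theta_iM_i=72\sum_jv_j^{2/p_i}e_{ij}\wt{e_{ij}}$ converges in $L^{p_i/2}$ by dominated convergence, so its sum is a nonzero function in $H^{p_i/2}$. In particular, there is an outer function $o_i\in H^{p_i}$ with $|o_i|^2=M_i$. Put
\[
h=\ov{\theta_2}zF,\qquad
S=\begin{pmatrix}M_1&h\\ \ov h&M_2\end{pmatrix},\qquad
\Delta=\diag(o_1,o_2),\qquad D=\diag(\theta_1,\theta_2).
\]
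Then $S=\Delta V\Delta^*$ with $\frac12I\le V\le\frac32I$. By the Wiener--Masani theorem \cite{WM}, a bounded and uniformly positive matrix function on $\T$ factors as $V=QQ^*$, where $Q$ and $Q^{-1}$ have entries in $H^\infty$. Let $O=\Delta Q$. Then $S=OO^*$, so $O_{ik}\in H^{p_i}$ and $|O_{i1}|^2+|O_{i2}|^2=M_i$. Moreover,
\[
\ov z\,O^*D=O^{-1}\,\ov z\,SD
=Q^{-1}\Delta^{-1}\begin{pmatrix}\ov z\theta_1M_1&F\\ F^\sharp&\ov z\theta_2M_2\end{pmatrix}
\]
has entries in the Smirnov class. These entries are the functions $\theta_i\ov z\,\ov{O_{ik}}\in L^{p_i}$, which therefore belong to $H^{p_i}$. This means that $O_{ik}\in K^{p_i}_{\theta_i}$. Finally, $h=O_{11}\ov{O_{21}}+O_{12}\ov{O_{22}}$, that is,
\[
F=O_{11}\wt{O_{21}}+O_{12}\wt{O_{22}}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of the sufficiency]
Assume \eqref{eqn:cond}. By \eqref{eqn:cond2} and Lemma \ref{lem:level}(1), Proposition \ref{prop:factor} applies. Let $A_\varphi$ be bounded, with $\varphi\in L^s$, $s>1$. By density, the inequality $|L_\varphi(fg)|\le\|A_\varphi\|\|f\|_p\|g\|_{p'}$ holds for $f\in K^t_{\theta_1}$ and $g\in K^t_{\theta_2}$, where $t=\max(2s',q)$. Hence
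\[
|L_\varphi(F)|\le B\,\|A_\varphi\|\,\|F\|_1\qquad(F\in Y_\Theta\cap H^\infty).
\]
The Hahn--Banach theorem gives $\psi\in L^\infty$ with $L_\psi=L_\varphi$ on $Y_\Theta\cap H^\infty$ and
\begin{equation}\label{eqn:symbolbound}
\|\psi\|_\infty\le B\,\|A_\varphi\|.
\end{equation}
By \eqref{eqn:form}, $A_\psi=A_\varphi$.
\end{proof}

\subsection{Proof of the necessity}

Given $\theta$ and $\lambda\in\D$, we define
\[
F^\theta_\lambda:=\frac{k^\theta_\lambda-\ov{c_\theta(\lambda)}\,\wt k^\theta_\lambda}{1-\ov\lambda z}.
\]
Up to the factor $1-|\lambda|^2$, this is the reproducing kernel at $\lambda$ of $Y_\theta\cap H^2$ for the norm of $L^2(|1-\ov\lambda z|^2dm)$. We will only use the properties in the next lemma, which is the central step of the proof.

\begin{lem}\label{lem:key}
The function $F^\theta_\lambda$ belongs to $Y_\theta\cap H^\infty$. If $|c_\theta(\lambda)|<1$, then $F^\theta_\lambda\ne0$ and, with an absolute constant,
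\begin{equation}\label{eqn:key}
\frac{F^\theta_\lambda(\lambda)}{\|F^\theta_\lambda\|_1}\gtrsim
\frac{1-|c_\theta(\lambda)|^2}{(1-|\lambda|^2)\log(e/u_\theta(\lambda))}.
\end{equation}
\end{lem}

\begin{proof}
Write $F=F^\theta_\lambda$, $k=k^\theta_\lambda$, $a=\theta(\lambda)$ and $c=c_\theta(\lambda)$. Note that $c=\wt k(\lambda)/k(\lambda)$. Clearly $F\in H^\infty$, and on $\T$
\[
\theta\,\ov z^2\,\ov F=\frac{\wt k-c\,k}{z-\lambda}.
\]
The numerator vanishes at $\lambda$, so this function is in $H^\infty$. Thus $F\in Y_\theta$.

The kernel $k$ is invertible in $H^\infty$, and $|\wt k|=|k|$ on $\T$. So the Schur transform $\sigma:=\wt k/k$ is an inner function, possibly constant, with $\sigma(\lambda)=c$. Dividing $F$ by $k$ we obtain
\[
F=G_0\,G_1,\qquad
G_0=\frac{1-\ov a\,\theta}{1-\ov\lambda z},\qquad
G_1=\frac{1-\ov c\,\sigma}{1-\ov\lambda z}.
\]
In particular,
\begin{equation}\label{eqn:value}
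F(\lambda)=\frac{(1-|a|^2)(1-|c|^2)}{(1-|\lambda|^2)^2}.
\end{equation}

For the second factor we use $|G_1|\le2/|1-\ov\lambda z|$. For the first one we use L\"owner's lemma, which says that $\theta$ carries the harmonic measure at $\lambda$ to the harmonic measure at $a$. We get
\begin{align*}
\|F\|_1
&\le\frac2{1-|\lambda|^2}\int_\T|1-\ov a\,\theta(z)|\,\frac{1-|\lambda|^2}{|1-\ov\lambda z|^2}\,dm(z)\\
&=\frac2{1-|\lambda|^2}\int_\T\frac{1-|a|^2}{|1-\ov aw|}\,dm(w)
\lesssim\frac{1-|a|^2}{1-|\lambda|^2}\,\log\frac e{1-|a|^2}.
\end{align*}
Together with \eqref{eqn:value}, this is \eqref{eqn:key}.
\end{proof}

The function $\Theta=\theta_1\theta_2$ is not an automorphism of $\D$, so $|c_\Theta|<1$ on $\D$. We may therefore define
\[
R(\lambda):=\frac{F^\Theta_\lambda(\lambda)}{\kappa(\lambda)\,\|F^\Theta_\lambda\|_1}\qquad(\lambda\in\D).
\]

\begin{prop}\label{prop:R}
If $R$ is bounded on $\D$, then \eqref{eqn:cond} holds.
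\end{prop}

\begin{proof}
We check \eqref{eqn:cond2}. By \eqref{eqn:key} and \eqref{eqn:kappa},
\begin{equation}\label{eqn:hyp}
1-|c_\Theta|^2\lesssim(u_{\theta_1}u_{\theta_2})^{1/q}\log\frac e{u_\Theta}\quad\text{on }\D.
\end{equation}
By \eqref{eqn:u}, the right-hand side is at most $u_\Theta^{2/q}\log(e/u_\Theta)$, which tends to $0$ with $u_\Theta$. Lemma \ref{lem:retract} shows that $\Theta$ is one-component.

Fix $r$ such that $\Omega=\Omega_r(\Theta)$ is connected and contains $0$. By Lemma \ref{lem:level}(2), it remains to prove that $\sup_\Omega|\theta_i|<1$ for $i=1,2$.

Suppose that $\lambda_n\in\Omega$ and $u_{\theta_i}(\lambda_n)\to0$. We may assume that $\lambda_n\to\zeta\in\T$. Since $u_\Theta(\lambda_n)\ge1-r^2$, \eqref{eqn:hyp} gives $|c_\Theta(\lambda_n)|\to1$. Let $\tau_n(z)=(\lambda_n-z)/(1-\ov{\lambda_n}z)$. A subsequence of $\Theta\circ\tau_n$ converges locally uniformly to a function $g:\D\to\D$ with $|g(0)|\le r$ and $|g'(0)|=1-|g(0)|^2$. By the Schwarz--Pick lemma, $g$ is an automorphism of $\D$.

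On the other hand, $\tau_n$ maps $[0,\lambda_n]$ onto itself. So Lemma \ref{lem:level}(4) gives $|g(t\zeta)|^2\le r$ for $0\le t<1$, which is impossible for an automorphism.
\end{proof}

\begin{proof}[Proof of the necessity]
It suffices to prove the last assertion of the theorem. Assume that \eqref{eqn:cond} fails. By Proposition \ref{prop:R} there are $\lambda_n\in\D$ with $s_nR(\lambda_n)\to\infty$. Let $F_n=F^\Theta_{\lambda_n}/\|F^\Theta_{\lambda_n}\|_1$. For a summable sequence $t=(t_j)$, define $\ell_t\in W_p^*$ by
\[
\ell_t(F):=\sum_{j=1}^\infty t_js_j\,\frac{F(\lambda_j)}{\kappa(\lambda_j)}.
\]
By Lemma \ref{lem:five}, $F_n\in W_p$. So $t\mapsto\ell_t(F_n)$ is a bounded functional on the space of summable sequences, and its norm is at least $s_nR(\lambda_n)$. The uniform boundedness principle gives $t$ with $\sum_j|t_j|\le1$ and $\sup_n|\ell_t(F_n)|=\infty$.

Let $A_\varphi$, $\varphi\in L^{q'}$, be the bounded operator attached to $\ell_t$ by Corollary \ref{cor:functional}. Since $\|F_n\|_1=1$, that corollary shows that $A_\varphi$ has no bounded symbol. Finally,
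\[
A_\varphi=\sum_{j=1}^\infty t_js_j\,\frac{T_{\lambda_j}}{\kappa(\lambda_j)},
\]
so the distance from $A_\varphi$ to the operators of rank less than $n$ is at most $\sum_{j\ge n}|t_j|s_j\le s_n$.
\end{proof}

\section{Proof of Theorem \ref{thm:main2}}\label{sect:2}

(1) If \eqref{eqn:cond} holds, Proposition \ref{prop:factor} gives $W_p=Y_\Theta$, with two products. Conversely, if $W_p=Y_\Theta$, the two norms are equivalent by the open mapping theorem. Then
\[
|F(\lambda)|\le\kappa(\lambda)\|F\|_{W_p}\lesssim\kappa(\lambda)\|F\|_1\qquad(F\in Y_\Theta,\ \lambda\in\D).
\]
So $R$ is bounded, and Proposition \ref{prop:R} gives \eqref{eqn:cond}.

(2) If $\theta$ is one-component, then $\mathcal C_p(\theta)=\mathcal C_1(\theta)$ by the theorem of Aleksandrov \cite{Ale} quoted in the introduction. Assume that $\theta$ is not one-component. By Lemma \ref{lem:retract} there are $\lambda_n\in\D$ with $u_n:=u_\theta(\lambda_n)\to0$ and $|c_\theta(\lambda_n)|<1/2$. Put
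\[
w_n=\|k^\theta_{\lambda_n}\|_{p'}^{-p},\qquad F_n=F^\theta_{\lambda_n}/\|F^\theta_{\lambda_n}\|_1\in K^1_\theta.
\]
By Lemmas \ref{lem:kernel} and \ref{lem:key},
\[
w_nF_n(\lambda_n)\gtrsim\frac{u_n^{-p/q}}{\log(e/u_n)}\longrightarrow\infty.
\]
Passing to a subsequence, we may assume that $w_nF_n(\lambda_n)\ge4^n$.

Let $\mu$ be the sum of the point masses $2^{-n}w_n$ at $\lambda_n$, $n\ge1$. Then $\int|f|^pd\mu\le\|f\|_p^p$ for $f\in K^p_\theta$. Taking $f=k^\theta_0$, which is bounded away from zero, we see that $\mu$ is finite. Thus $\mu\in\mathcal C_p(\theta)$. But $\int|F_n|\,d\mu\ge2^n$, so $\mu\notin\mathcal C_1(\theta)$.\qed

\section{Proof of Theorem \ref{thm:main3}}\label{sect:3}

In this section $p=2$, $\theta_1=\theta_2=\theta$, and all implicit constants are absolute. We write $\delta=\delta(\theta)$ and $\omega(t)=t\log(e/t)$. The function $\omega$ is increasing on $(0,1]$, and $\omega(t)\le2\omega(t/2)$.

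\subsection{The two estimates}

Let $\max(3/4,1-\delta)<r<1$. Then $\Omega_{r^2}(\theta^2)=\Omega_r(\theta)$ is connected, and $u_\theta\ge u_{\theta^2}/2$. By Proposition \ref{prop:factor} and \eqref{eqn:symbolbound}, $N(\theta)\lesssim1/(1-r)$. Hence $N(\theta)\lesssim1/\delta$.

For the lower bound, apply Corollary \ref{cor:functional} to the evaluation at $\lambda$ and to $F^\theta_\lambda\in Y_\theta\subset Y_{\theta^2}$. Since $\|T_\lambda\|=u_\theta(\lambda)/(1-|\lambda|^2)$, Lemma \ref{lem:key} gives
\[
1-|c_\theta(\lambda)|^2\lesssim N(\theta)\,\omega(u_\theta(\lambda))\qquad(\lambda\in\D).
\]
If $\delta=1$ there is nothing to prove, because $N(\theta)\ge1$. Otherwise let $\delta<t<1$. By Lemma \ref{lem:retract} there is $\lambda$ with $|\theta(\lambda)|>1-t$ and $|c_\theta(\lambda)|<1/2$. Then $u_\theta(\lambda)\le2t$, so $1\lesssim N(\theta)\,\omega(t)$. Letting $t\to\delta$ we get $N(\theta)\gtrsim1/\omega(\delta)$.

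\subsection{Sharpness of the lower bound}

Let $\theta(z)=(z^2-a)/(1-az^2)$, with $1/2\le a<1$. The set $\Omega_r(\theta)$ is the preimage under $z^2$ of a disc. It is connected exactly when that disc contains $0$, that is, when $r>a$. So $\delta=1-a$.

The functions
\[
e_\pm(z)=\Bigl(\frac{1-a^2}2\Bigr)^{1/2}\frac{1\pm z}{1-az^2}
\]
form an orthonormal basis of $K^2_\theta$. For $z=e^{it}$ we have
\[
|e_\pm|^2=(1\pm\cos t)P,\qquad e_+\ov{e_-}=-e_-\ov{e_+}=iP\sin t,\qquad P:=\frac{1-a^2}{\delta^2+4a\sin^2t}.
\]
Hence every $h$ in the span of the products $f\ov g$, $f,g\in K^2_\theta$, has the form $h=\alpha|e_+|^2+\beta|e_-|^2+\gamma e_+\ov{e_-}$. Now
\[
\int_\T h\,dm=\alpha+\beta,\qquad\int_\T h\cos t\,dm=\frac{1+a}2\,(\alpha-\beta),
\]
so $|\alpha|+|\beta|\le3\|h\|_1$. The odd part of $h$, as a function of $t$, is $i\gamma P\sin t$, and $\|P\sin t\|_1\simeq\omega(\delta)$. So $|\gamma|\lesssim\|h\|_1/\omega(\delta)$. Therefore, for every symbol $\varphi$,
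\[
\Bigl|\int_\T\varphi h\,dm\Bigr|\le\|A_\varphi\|\,(|\alpha|+|\beta|+|\gamma|)\lesssim\frac{\|A_\varphi\|\,\|h\|_1}{\omega(\delta)}.
\]
By the Hahn--Banach theorem, $N(\theta)\lesssim1/\omega(\delta)$.

\subsection{Sharpness of the upper bound}

Let $0<\varepsilon<1/2$, $\rho=1-\varepsilon$ and $n=\lceil\log(1/\varepsilon)\rceil$. Put
\[
\tau_s(z)=\frac{z+\tanh s}{1+z\tanh s},\qquad b(z)=\frac{z-i\rho}{1+i\rho z},\qquad\theta=\prod_{j=0}^nb\circ\tau_{-j}.
\]
The zeros of $\theta$ are $a_j=\tau_j(i\rho)$, $0\le j\le n$, and
\begin{equation}\label{eqn:b}
1-|b\circ\tau_{-j}(\tanh s)|^2\simeq\frac\varepsilon{\cosh^2(s-j)}\qquad(s\in\mathbb R).
\end{equation}
The union of the segment $[0,\tanh n]$ and the arcs $\tau_j([0,i\rho])$ is connected and contains all the zeros. On this set $u_\theta\gtrsim\varepsilon$, by \eqref{eqn:b} and because $|b|\le\rho$ on $[0,i\rho]$. Every component of a level set of a finite Blaschke product contains a zero, so $\delta\gtrsim\varepsilon$.

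Summing \eqref{eqn:b} over $j$ we get $u_\theta\lesssim\varepsilon$ on $(-1,1)$. For $x=\tanh s$ and $y=\tanh t$, the Schwarz--Pick lemma then gives $|\theta(x)-\theta(y)|\lesssim\varepsilon|s-t|$, and so
\[
|k^\theta_y(x)|\sqrt{(1-x^2)(1-y^2)}\lesssim\varepsilon\,\frac{1+|s-t|}{\cosh(s-t)}.
\]
Let $J:K^2_\theta\to L^2(-1,1)$ be the restriction map. The operator $JJ^*$ has kernel $k^\theta_y(x)$. After the change of variable $x=\tanh s$, Young's inequality shows that $\|J\|^2\lesssim\varepsilon$. Hence the functional
\[
\ell(F):=\int_{-1}^1F(x)\,dx
\]
has norm $\lesssim\varepsilon$ on $W_2$.

We test it on
\[
F:=(\ov{a_n}-\ov{a_0})\,k^\theta_{a_0}k^\theta_{a_n}=\frac{\ov{a_n}}{1-\ov{a_n}z}-\frac{\ov{a_0}}{1-\ov{a_0}z}.
\]
Since $1-|a_j|\simeq\varepsilon e^{-2j}$, we have $\|F\|_1\lesssim n+\log(1/\varepsilon)\lesssim n$. On the other hand,
\[
\operatorname{Re}\ell(F)=\log\Bigl|\frac{1+a_n}{1-a_n}\Bigr|-\log\Bigl|\frac{1+a_0}{1-a_0}\Bigr|=2n.
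\]
By Corollary \ref{cor:functional}, $N(\theta)\gtrsim1/\varepsilon\gtrsim1/\delta$. Combined with the upper bound, this gives $\delta\simeq\varepsilon$ and $N(\theta)\simeq1/\delta$.\qed

\end{document}
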